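# Many periodic orbits of prime period for Hamiltonian diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions above two, the general existence theorems for periodic orbits of Hamiltonian diffeomorphisms give one orbit for each large prime period. That is about $T/\log T$ orbits of period at most $T$. We improve this by a power of $T$. On $\mathbb{CP}^n$, a Hamiltonian diffeomorphism whose iterates are nondegenerate has either exactly $n+1$ periodic points or at least $cT^2/\log T$ such orbits. On a closed symplectically aspherical manifold, a symplectically degenerate maximum forces at least $cp$ distinct orbits of every large prime period $p$. On such a manifold, every Hamiltonian diffeomorphism has at least $cT^{3/2}/\log T$ orbits of period at most $T$.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected, and let $\varphi$ be a Hamiltonian diffeomorphism. We call $M$ *aspherical* if $[\omega]$ and $c_1$ vanish on $\pi_2(M)$. We call it *monotone* if they are positively proportional there and $\omega(\pi_2(M))=\rho\mathbb Z$ with $\rho>0$.

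Write $\operatorname{Fix}\varphi$ for the set of contractible fixed points. For a prime $p$, an orbit of $\varphi$ in $\operatorname{Fix}\varphi^p$ is *simple* if it has $p$ points. Let $s_p$ be the number of simple orbits. Let $P(T)\le\infty$ be the number of periodic orbits of period at most $T$. We count orbits, not points.

An isolated fixed point is a *symplectically degenerate maximum* (SDM) if, for some capping, its mean index is zero and its local Floer homology in degree $n$ is nonzero. When $\operatorname{Fix}\varphi$ is finite, put
$$N(\varphi;\mathbb K)=\sum_{x\in\operatorname{Fix}\varphi}\dim HF^{\rm loc}(x;\mathbb K).$$

### Known results

Kerman [Ke, Theorem 1.3] gave a symplectic proof that a Hamiltonian diffeomorphism of $S^2$ with at least three fixed points, and finitely many points of each period, has unbounded periods. His motivation was to extend the period growth theorem of Franks and Handel [FH] to manifolds such as $\mathbb{CP}^n$. He also proved [Ke, Theorem 1.4] that on a rational weakly monotone manifold an SDM forces $s_p\ge1$ for infinitely many $p$, provided $\operatorname{Fix}\varphi$ is finite.

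On $S^2$, Albach [Alb] has since shown that three periodic points force $\liminf\log P(T)/\log T\ge2$. In higher dimensions, the best general results known to me are the following, where $\operatorname{Fix}\varphi$ is assumed finite.

* Suppose $M$ is monotone with semisimple even quantum homology over $\mathbb Q$, and $N(\varphi;\mathbb Q)>\dim H_*(M;\mathbb Q)$. Then $s_p\ge1$ for all large $p$ (Shelukhin [Sh]). See [All] for another proof on $\mathbb{CP}^n$, and [AL, BX] for other manifolds.
* If $M$ is aspherical, then $s_p\ge1$ for all large $p$ (Salamon–Zehnder [SaZ], Hingston [Hi], Ginzburg [Gi]).
* On any closed $M$, an SDM forces infinitely many periodic orbits, with the growth rate given by the prime number theorem (Bai–Shelukhin–Wilkins–Xu [BSWX]).

These results give growth of order $T/\log T$. Albach, Hryniewicz and Oancea [AHO] ask whether infinitely many periodic orbits always force $\liminf\log P(T)/\log T\ge2$. They single out aspherical manifolds (their Problem 2) and $\mathbb{CP}^n$ (their Problem 3).

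### New results

Suppose $\operatorname{Fix}\varphi^p$ is finite. The *weight* of an orbit in it is $\dim HF^{\rm loc}(\varphi^p,y;\mathbb F_p)$, where $y$ is any one of its points. A nondegenerate orbit has weight $1$. Let $O_p$ be the total weight of all orbits in $\operatorname{Fix}\varphi^p$.

Let $\beta$ denote the greatest length of a finite bar in the Floer barcode over $\mathbb F_p$. Let $\beta_{\rm tot}$ denote the sum of the lengths of the finite bars, counted modulo recapping.

**Theorem A.** *Let $M$ be monotone and $\operatorname{Fix}\varphi$ finite.*

1. *For every odd prime $p$ with $\operatorname{Fix}\varphi^p$ finite,*
$$p\,\beta_{\rm tot}(\varphi)\le\beta(\varphi^p)\,O_p .$$
2. *Suppose that $QH_{\rm ev}(M;\mathbb Q)$ is semisimple and $N(\varphi;\mathbb Q)>\dim H_*(M;\mathbb Q)$. Then there is $c>0$ such that, for every large prime $p$, either $s_p=\infty$ or the simple orbits of period $p$ have total weight at least $cp$.*

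In Shelukhin's inequality, $O_p$ is replaced by the number of finite bars of $\varphi^p$, which is about $pO_p/2$. Thus Theorem A gains a factor of order $p$ under the same hypotheses.

**Corollary.** *Let $M$ be monotone with $QH_{\rm ev}(M;\mathbb Q)$ semisimple, for example $M=\mathbb{CP}^n$. Suppose all iterates of $\varphi$ are nondegenerate. Then either $\varphi$ has exactly $\dim H_*(M;\mathbb Q)$ contractible periodic points, or $P(T)\ge cT^2/\log T$ for some $c>0$ and all large $T$.*

This answers Problem 3 of [AHO] in the nondegenerate case. The next two theorems count distinct orbits and assume no nondegeneracy.

**Theorem B.** *Let $M$ be aspherical and $\operatorname{Fix}\varphi$ finite. Assume one of the following.*

1. *$\varphi$ has an SDM.*
2. *For some $\Delta_0\ne0$, the Lefschetz indices of the points of $\operatorname{Fix}\varphi$ with mean index $\Delta_0$ have nonzero sum.*

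*Then there is $c>0$ such that $s_p\ge cp$ for every large prime $p$.*

**Theorem C.** *Every Hamiltonian diffeomorphism of an aspherical $M$ satisfies*
$$P(T)\ge c\,T^{3/2}/\log T$$
*for some $c>0$ and all large $T$. More precisely, suppose $\operatorname{Fix}\varphi$ is finite. Then there is $C$ such that, for all large $T$ and all $2\le X\le\sqrt T$, at most $CX^2/\log X$ primes $p\in[T/2,T]$ have $s_p\le X$.*

These results have three limitations. For degenerate periodic points, Theorem A counts orbits with weights. Theorem B strengthens the conclusion of Kerman's SDM theorem only on aspherical manifolds. Theorem C raises the unconditional exponent in Problem 2 from $1$ to $3/2$, not to the conjectured $2$.

### Methods and credit

The main input is the $\mathbb Z/p$ localization theorem of Seidel [Se], Shelukhin–Zhao [ShZ] and Shelukhin [Sh].

For Theorem A we count generators of Floer homology as a $\mathbb Z/p$-module, instead of its dimension. Smith inequalities with invariants appear in [Se, ShZ], and averaging over action windows follows [All].

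For Theorem B we use a comparison Hamiltonian as in [Gi] and Ostrover's displacement argument [Os]. With these we show that the class of the SDM becomes divisible by a high power of the equivariant parameter.

For Theorem C we compare many prime iterates at once. The comparison of nearby prime iterates by Hofer continuity is due to Gürel [Gü].

## 2. Floer-theoretic input

We use the conventions of [Sh]. The action is $\int H-\int\omega$, and the differential decreases it. A small nondegenerate maximum has Conley–Zehnder index $\mu=n$. Hamiltonians are one-periodic, $H$ generates $\varphi$, and $H^{(k)}(t,\cdot)=kH(kt,\cdot)$.

A *window* is an interval whose ends are not action values. We move ends slightly, without comment, to ensure this. A window is *thin* if it contains exactly one action value. For degenerate Hamiltonians, homology in a window is that of a sufficiently small nondegenerate perturbation. There are natural maps when the ends of a window move to the right.

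We use the following standard facts over any field.

**(F1) Local homology** [SaZ, GG2, Sh]. The action and the mean index $\Delta$ are homogeneous under iteration, and $\Delta$ is continuous. Nondegenerate orbits satisfy $|\mu-\Delta|<n$. The local homology of an isolated orbit is supported in $[\Delta-n,\Delta+n]$.

If the fixed points are isolated, the homology of a thin window is the direct sum of the local homologies at that action value. For a sufficiently short window and a sufficiently small perturbation, this splitting holds on the chain level.

**(F2) Iteration** [GG2, Sh]. If $\operatorname{Fix}\varphi$ is finite, then for all large primes $p$ and all $x\in\operatorname{Fix}\varphi$ we have $HF^{\rm loc}(x^p)\cong HF^{\rm loc}(x)$ up to a shift of degree.

Only finitely many free homotopy classes contain one-periodic orbits. So, for large $p$, every orbit in $\operatorname{Fix}\varphi^p$ is either simple or a point of $\operatorname{Fix}\varphi$.

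**(F3) Barcodes** [PS, UZ, Sh]. If $\operatorname{Fix}\varphi$ is finite, the groups $HF(H;(-\infty,t))$ are described by a graded barcode with the following properties.

* The left end of a bar of degree $d$ is the action of an orbit with $HF^{\rm loc}_d\ne0$.
* The group $HF(H;I)$ has a basis indexed by the bars with exactly one end in $I$. A natural map sends a basis element to the one belonging to the same end of the same bar, or to zero if there is none.
* The barcode depends only on the mean of $H$ and the homotopy class, with fixed endpoints, of its flow.
* If $\|H-H'\|_\infty\le e$, there is a degree-preserving partial matching of the two barcodes. It moves ends by at most $e$ and matches all bars longer than $2e$.
* For aspherical $M$, the infinite bars have degrees in $[-n,n]$.
* For monotone $M$, the ungraded barcode is $\rho$-periodic. It has $b=\dim H_*(M)$ infinite bars and $(N(\varphi)-b)/2$ finite bars per period.

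Now let $p$ be an odd prime and $G=\mathbb Z/p$, and use coefficients in $\mathbb F_p$. Put
$$V(I)=HF(H^{(p)};I),\qquad \mathcal R=\mathbb F_p[u]\otimes\Lambda(\theta),\qquad\deg u=-2,\quad\deg\theta=-1 .$$
Let $\mathcal R^i$ be the span of the monomials of degree at most $-i$.

**(E1) Equivariant theory** [PS, ShZ, Sh]. Loop rotation makes $V(I)$ a graded $G$-module, compatibly with the exact sequences of windows. In the splitting (F1), the group $G$ permutes the summands as $\varphi$ permutes the periodic points.

There is an $\mathbb F_p[u]$-linear differential on $CF(H^{(p)};I)\otimes\mathcal R$ preserving the filtration by the $\mathcal R^i$. Denote its homology by $E(I)$, or by $E(H;I)$. The spectral sequence of this filtration has first page $V(I)\otimes\mathcal R$ and second page
$$H^i(G;V_j(I))\ \Longrightarrow\ E_{j-i}(I),$$
on which $u$ acts by the periodicity class. We write $\pi:E(I)\to V(I)^G$ for the edge map. It vanishes on $uE(I)$.

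Windows give long exact sequences for $E$. If $H\ge H'$, there are continuation maps $E(H;I)\to E(H';I)$, compatible with the maps between windows. All these maps are $\mathbb F_p[u]$-linear. They come from filtered chain maps that induce the usual maps on $V$.

The references complete in $u$. We use $E$ only in bounded windows, where the grading makes completion unnecessary.

**(E2) Localization, aspherical case** [ShZ]. We have
$$\operatorname{rank}_{\mathbb F_p[u]}E(I)=2\dim HF(H;I/p).$$

**(E3) Localization, monotone case** [Sh, proof of Theorem D]. Suppose $\operatorname{Fix}\varphi^p$ is finite. Extending scalars to $\mathbb F_p((u))$ gives the Tate complex, whose homology in $I$ has dimension $\operatorname{rank}E(I)$. Its barcode is $\rho$-periodic, with $2b$ infinite bars per period. Its finite bar lengths per period are those of $\varphi$ multiplied by $p$, each taken twice.

## 3. Two algebraic lemmas

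For a finite-dimensional $G$-module $V$, put $\nu(V)=\dim V^G$.

**Lemma 1.**

(a) *The number $\nu$ does not increase on passing to submodules or quotients, and it is subadditive in exact sequences.*

(b) *$\operatorname{rank}E(I)\le2\nu(V(I))$.*

(c) *If $V_d(I)=V_{d+1}(I)=V_{d+2}(I)=0$, then $u:E_{d+2}(I)\to E_d(I)$ is bijective.*

(d) *If $V_j(I)$ is a free $\mathbb F_p[G]$-module for all $j>d$, then $\pi:E_d(I)\to V_d(I)^G$ is bijective.*

(e) *If the natural maps $V(I_0)\to V(I_1)\to\dots\to V(I_{2J})$ are all zero, then $E(I_0)$ maps into $u^JE(I_{2J})$.*

*Proof.* (a) Let $\sigma$ generate $G$. Then $\nu=\dim\ker(\sigma-1)=\dim\operatorname{coker}(\sigma-1)$. The kernel is left exact and the cokernel is right exact.

(b) For even $i$, the group $H^i(G;V_j)$ is a quotient of $\ker(\sigma-1)$. For odd $i$, it is a subspace of $\operatorname{coker}(\sigma-1)$. Hence $\dim E_d\le\nu(V)$ for every $d$. The rank equals $\dim E_d+\dim E_{d-1}$ for $d\ll0$.

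(c) Let $Y$ be the homology of the complex reduced modulo $u$. Then $Y_e=0$ whenever $V_e=V_{e+1}=0$. Apply the exact sequence
$$Y_{d+1}\to E_{d+2}\xrightarrow{u}E_d\to Y_d .$$

(d) The groups $H^i(G;V_j)$ vanish for $i>0$ and $j>d$. So $V_d^G$ is the only term of total degree $d$, and all differentials leaving it have zero target.

(e) Take a cycle with coefficients in $\mathcal R^i$. A filtered map that is zero on the first page sends it to a cycle homologous to one with coefficients in $\mathcal R^{i+1}$. Iterate, and use $\mathcal R^{2J}=u^J\mathcal R$. ∎

Suppose $\operatorname{Fix}\varphi^p$ is finite and $W$ is a thin window for $H^{(p)}$. By (F1) and (E1),
$$V(W)=V'\oplus V''.\tag{1}$$
Here $V'$ comes from points fixed by $\varphi$, and $V''$ comes from simple orbits. The module $V''$ is free, because $G$ permutes its summands freely. Each simple orbit at this action value contributes its weight to $\nu(V'')$.

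**Lemma 2.** *Let $M$ be aspherical, $p$ large, $\operatorname{Fix}\varphi^p$ finite and $W$ thin. Then*
$$\dim E_d(W)=\nu(V''_d)+\sum_{j\ge d}\dim V'_j ,$$
*and $\pi$ maps the $u$-torsion of $E(W)$ into $V''$.*

*Proof.* By (E2), (F1) and (F2), the rank of $E(W)$ is $2\dim V'$. The second page is $H^*(G;V')\oplus(V'')^G$, which has rank at most $2\nu(V')$. So $G$ acts trivially on $V'$, and the second page is
$$(V'\otimes\mathcal R)\oplus(V'')^G .$$

Its positive columns are torsion-free. The first nonzero higher differential would therefore lower the rank, which is impossible. Hence the spectral sequence degenerates, and the formula follows. The image under $\pi$ of a torsion element is torsion on this page, so it lies in $(V'')^G$. ∎

For aspherical $M$, call an integer $m$ *vacant* for $p$ if no point of $\operatorname{Fix}\varphi^p$ has mean index in $[m-n-1,m+n+1]$. Action and mean index are constant along orbits of $\varphi$. So each orbit prevents at most $2n+3$ integers from being vacant.

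## 4. Proof of Theorem A

**Part 1.** Fix $B>\beta(\varphi^p)$. The actions of the cappings of an orbit in $\operatorname{Fix}\varphi^p$ form a coset of $\rho\mathbb Z$. Define
$$w(t)=\sum_{\text{orbits}}(\text{weight})\cdot\#\{\text{actions of the orbit in }(t,t+B)\}.$$
This function is $\rho$-periodic, and $\int_0^\rho w=B\,O_p$. Divide $(t,t+B)$ into thin windows. Then (1) and Lemma 1(a) give, for almost every $t$,
$$\nu(V(t,t+B))\le w(t).$$

Let $Q^t$ be the kernel of $V(-\infty,t)\to HF(H^{(p)})$. All finite bars are shorter than $B$, so $Q^t$ already dies in $V(-\infty,t+B)$. Hence $Q^t$ is the image of the connecting map from $V(t,t+B)$. Therefore
$$\nu(Q^t)\le w(t).\tag{2}$$

Choose an integer $m$ so that $\ell=m\rho$ exceeds both $B$ and $p\,\beta(\varphi)$. Let $\iota:V(-\infty,t)\to V(-\infty,t+\ell)$ be the natural map. We have an exact sequence of $G$-modules
$$0\to\operatorname{coker}\iota\to V(t,t+\ell)\to\ker\iota\to0 .$$

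Here $\ker\iota=Q^t$, and consequently $\operatorname{im}\iota\cap Q^{t+\ell}=0$. So $Q^{t+\ell}$ embeds in $\operatorname{coker}\iota$. The quotient has dimension $mb$, the number of infinite bars starting in $(t,t+\ell)$. By (2) and Lemma 1(a),(b),
$$\operatorname{rank}E(t,t+\ell)\le2\nu(V(t,t+\ell))\le2mb+4w(t).\tag{3}$$

Let $q(t)$ be the number of finite bars of the Tate barcode that contain $t$. By (E3) and the choice of $\ell$,
$$\operatorname{rank}E(t,t+\ell)=2mb+2q(t),\qquad\int_0^\rho q=2p\,\beta_{\rm tot}(\varphi).$$
Comparison with (3) gives $q\le2w$ almost everywhere. Integrating gives $p\,\beta_{\rm tot}(\varphi)\le B\,O_p$. Now let $B$ decrease to $\beta(\varphi^p)$.

**Part 2.** For large $p$, the algebra $QH_{\rm ev}(M;\mathbb F_p)$ is semisimple, and $b$ and $N(\varphi)$ are the same over $\mathbb F_p$ as over $\mathbb Q$ [Sh, §2]. By [Sh, Theorem B], semisimplicity implies $\beta(\psi)\le B_M$ for every Hamiltonian diffeomorphism $\psi$. The constant $B_M$ depends only on $(M,\omega)$.

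Since $N(\varphi)>b$, the barcode of $\varphi$ has a finite bar. Its length is at least the least distance $\gamma>0$ between distinct action values of $H$. Part 1 gives $O_p\ge p\gamma/B_M$. By (F2), the fixed points contribute only $N(\varphi;\mathbb Q)$ to $O_p$. ∎

**Proof of the Corollary.** There are at least $b$ contractible fixed points, by (F3). If there are more than $b$ contractible periodic points, then some iterate $\psi=\varphi^k$ has $N(\psi;\mathbb Q)>b$.

By Theorem A, the map $\psi$ has at least $cp$ simple orbits for every large prime $p$. Summing over $p\le T/k$ gives at least $c'T^2/\log T$ orbits of $\psi$. Each lies in an orbit of $\varphi$ of period at most $T$. Each orbit of $\varphi$ contains at most $k$ of them. ∎

## 5. Proof of Theorem B

We may assume that $\operatorname{Fix}\varphi^p$ is finite.

### 5.1. The case of an SDM

Let $x$ be the SDM. We use its geometric characterization ([Gi]; [GG1, Proposition 5.8]). It says that $\varphi$ is generated by a Hamiltonian $K$ with two properties:

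* $x$ is a strict maximum of every $K_t$ on a fixed neighbourhood;
* the constant orbit $x$ has mean index $0$.

Normalize so that $K_t(x)=0$.

**Step 0: choices independent of $p$.** Take a Darboux ball $U=\{r<r_3\}$ centred at $x$, where $r=\pi|z|^2$. Choose it so small that $\overline U$ is displaceable and $K_t<0$ on $\overline U\setminus\{x\}$.

Fix $0<r_0<r_1<r_2<r_3$. Choose a smooth function $f$ such that

* $f=0$ on $[0,r_0]$, and $f$ is concave near $r_0$;
* $-1<f'<0$ on $(r_0,r_1)$, and $f(r_1)=-h_-$;
* $f'>0$ on $(r_1,r_2)$, and $f=h_+$ on $[r_2,r_3]$.

Let $F=f(r)$ on $U$ and $F=h_+$ elsewhere. Taking $h_->0$ small and $h_+>0$ large, we arrange that $F>K_t$ on $M\setminus\{x\}$.

Fix $0<\delta<\min(h_-,h_+/2)$ such that $K$ has no action value in $(0,\delta]$. Fix a nondegenerate Hamiltonian $D$ whose time-one map displaces $\overline U$, and put $B=4\|D\|_\infty+1$.

The one-periodic orbits of $F^{(p)}=pF$ in $U$ lie on the levels where $pf'(r)\in\mathbb Z$. They have
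$$\text{action }p\,a(r),\quad\text{where } a=f-rf',\qquad\text{and mean index }-2np\,f'(r).$$
The orbits outside $U$ are constant and have action $ph_+$.

By concavity, $a(r)\ge-r_0f'(r)>0$ just to the right of $r_0$. Hence the set
$$Z=\{r\in(r_0,r_3]:a(r)\in[-\delta,0]\}$$
is compact. The critical values $-h_-$ and $h_+$ lie outside $[-\delta,0]$, so $|f'|$ is bounded below on $Z$.

Thus, for large $p$, an orbit of $pF$ with action in $[-\delta p,0]$ is either a constant in $\{r\le r_0\}$ or has $|\Delta|>2n+3$. If $\Delta>0$, the orbit is simple, because then $-1<f'<0$.

**Step 1: perturbation.** Fix a large prime $p$. Choose $\tau>0$ so small that $W=(-\tau,\tau)$ is thin for $K^{(p)}$ and the chain-level splitting of (F1) holds in $W$.

Let $g$ be a radial function supported in $U$, with $g=r$ for $r\le r_1$. For small generic $\varepsilon>0$, the point $x$ is nondegenerate for the $p$-th iterates of $F-\varepsilon g$ and $K-\varepsilon g$. Make much smaller one-periodic perturbations of these two Hamiltonians, supported away from $x$. This gives $\widetilde F\ge\widetilde K$ with nondegenerate $p$-th iterates.

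For both iterates, $x$ has action $0$ and index $n$. Indeed, the Hessians at $x$ are negative definite, which gives $\mu\ge n$. The mean indices are close to $0$, which gives $\mu\le n$.

Near $\{r\le r_0\}$ we have $0<-p(f'-\varepsilon)<1$, so $x$ is the only orbit of $\widetilde F^{(p)}$ there. Let $I=(-\delta p,\tau')$, where $\tau'\in(0,\tau)$ is smaller than every positive action value of $\widetilde F^{(p)}$. By Step 0, each generator of $CF(\widetilde F^{(p)};I)$ is of one of three kinds:

* the point $x$, in degree $n$;
* a point of a simple orbit, in degree greater than $n+2$;
* a generator of degree less than $-n-2$.

**Step 2: $x$ lifts to an equivariant class.** Divide $I$ into thin windows for $\widetilde F^{(p)}$. In each of them, $V_j$ is free for $j>n$. In each of them except the top one, we also have $V_n=V_{n-1}=0$.

By Lemma 1(d), the class $[x]$ lifts to $E_n$ of the top window, and $E_{n-1}$ vanishes in every other window. The exact sequences then give a class
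$$\xi_F\in E_n(\widetilde F;I)\quad\text{with}\quad\pi(\xi_F)=[x].$$

**Step 3: divisibility.** We claim that the finite bars of $\widetilde F^{(p)}$ are shorter than $B$, and that its infinite bars start above $ph_+-B$.

Put $F_0=F-h_+$, which is supported in $U$. For $\lambda\in[0,p]$, the path $\varphi_{F_0}^{\lambda t}\varphi_D^t$ is generated by a Hamiltonian $L_\lambda$ with $\|L_\lambda-\lambda F_0\|_\infty\le\|D\|_\infty$.

Since $\varphi_D^1$ displaces $\overline U$, the fixed points of $\varphi_{F_0}^{\lambda}\varphi_D^1$ are those of $\varphi_D^1$. They lie outside $\overline U$ and are nondegenerate. The derivative in $\lambda$ of the action at such a point is the value of $F_0$ there, which is zero.

So the barcode of $L_\lambda$ varies continuously with ends in a fixed finite set. It is therefore constant, equal to the barcode of $D$. Thus the barcode of $\widetilde F^{(p)}-ph_+$ is within $2\|D\|_\infty$, plus an arbitrarily small error, of the barcode of the zero Hamiltonian. The latter consists of infinite bars starting at $0$. This proves the claim.

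Put
$$J=\lfloor\delta p/(4B)\rfloor,\qquad I_i=I+iB\quad(0\le i\le2J).$$
No infinite bar starts in any $I_i$. By the claim and (F3), each map $V(I_i)\to V(I_{i+1})$ is zero.

Both ends of $I_{2J}$ lie to the left of the corresponding ends of $(-\tau,\delta p)$. Lemma 1(e) now shows that the image of $\xi_F$ in $E(\widetilde F;(-\tau,\delta p))$ is divisible by $u^J$.

**Step 4: transfer to $K$.** Map $\xi_F$ to the window $W$, and apply continuation from $\widetilde F$ to $\widetilde K$. We obtain $\xi\in E_n(K;W)$ whose image in $E(K;(-\tau,\delta p))$ is divisible by $u^J$.

We show that $\pi(\xi)$ has a nonzero component in $HF^{\rm loc}_n(x^p)$. Use the linear monotone homotopy from $\widetilde F^{(p)}$ to $\widetilde K^{(p)}$. A continuation trajectory from $x$ to $x$ has energy at most zero, so it is constant.

This constant solution has Fredholm index $0$. Its linearization is the continuation equation for the Hessians at $x$. These Hessians also form a monotone family, because $\widetilde F-\widetilde K\ge0$ vanishes at $x$. The same energy inequality therefore shows that the linearization has zero kernel. Hence the constant solution is regular, and continuation sends $x$ to a cycle in which $x$ has coefficient $\pm1$.

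The complex $CF(\widetilde K^{(p)};W)$ splits into local complexes. All generators of the summand at $x$ have mean index close to $0$, hence degree at most $n$. A nonzero cycle of degree $n$ in that summand is therefore not a boundary. This proves the assertion about $\pi(\xi)$.

So $\pi(\xi)\notin V''$. By Lemma 2, $\xi$ is not divisible by $u$ in $E(K;W)/\text{torsion}$.

**Step 5: counting.** All groups now refer to $K$. Fix $1\le j\le J$. Modulo torsion, $\xi$ is not divisible by $u^j$ in $E(-\tau,\tau)$, but it is divisible by $u^j$ in $E(-\tau,\delta p)$.

Hence there is a thin window $(t_1,t_2)\subset(\tau,\delta p)$ across which this changes. That is, $\xi$ is not divisible by $u^j$ in $E(-\tau,t_1)/\text{torsion}$, but $\xi-u^j\eta$ is torsion for some $\eta\in E_{n+2j}(-\tau,t_2)$.

By the choice of $\delta$, all orbits with action in $(t_1,t_2)$ are simple. Lemma 1(d) gives $E(t_1,t_2)\cong V(t_1,t_2)^G$. This group is finite-dimensional, hence torsion. So the kernel of $E(-\tau,t_1)\to E(-\tau,t_2)$ is torsion.

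Suppose $V_{n+2j}(t_1,t_2)=0$. Then $\eta$ comes from some $\eta_0\in E(-\tau,t_1)$. It follows that $\xi-u^j\eta_0$ is torsion in $E(-\tau,t_1)$, a contradiction.

Therefore, for every $1\le j\le J$, some simple orbit has nonzero local homology in degree $n+2j$. By (F1), one orbit accounts for at most $n+1$ values of $j$. Hence
$$s_p\ge\frac1{n+1}\Big\lfloor\frac{\delta p}{4B}\Big\rfloor .\qquad∎$$

### 5.2. The Lefschetz condition

Choose $\eta>0$ so that $[\Delta_0-2\eta,\Delta_0+2\eta]$ contains neither $0$ nor any mean index of a fixed point other than $\Delta_0$.

Suppose $\operatorname{Fix}\varphi^p$ has fewer than $(\eta p-1)/(2n+3)$ orbits. Then there are vacant integers $m_-<p\Delta_0<m_+$, both within $\eta p$ of $p\Delta_0$.

After a small perturbation, the Floer complex has no generators in degrees $m_\pm$. The generators with degrees between $m_-$ and $m_+$ therefore span a direct summand. They are exactly the generators arising from points with mean index in $(m_-,m_+)$.

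For large $p$, this range of degrees is disjoint from $[-n,n]$, so the summand is acyclic. Hence the Lefschetz indices of $\varphi^p$ at these points sum to zero.

Simple orbits contribute multiples of $p$ to this sum. Fixed points satisfy $\operatorname{ind}(\varphi^p,x)\equiv\operatorname{ind}(\varphi,x)\pmod p$ [D]. So $p$ divides the nonzero sum in the hypothesis, which is impossible for large $p$. ∎

## 6. Proof of Theorem C

We may assume that $\operatorname{Fix}\varphi$ is finite. Since $HF_n(H;\mathbb Q)\ne0$, some fixed point $x$ has $HF^{\rm loc}_n(x;\mathbb Q)\ne0$. By universal coefficients, this group is nonzero over every field.

By (F1), $\Delta:=\Delta(x)\ge0$. If $\Delta=0$, then $x$ is an SDM, and Theorem B gives more than is claimed. So assume $\Delta>0$.

Normalize $H$ so that $x$ has action $0$. Choose $\delta>0$ such that $0$ is the only action value of $H$ in $[-\delta,\delta]$. Fix $L>\|H\|_\infty$.

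Let $T$ be large and $2\le X\le\sqrt T$. Put
$$\mathcal P=\{p\in[T/2,T]\text{ prime}:s_p\le X\},$$
and assume that $\mathcal P$ is nonempty. The constants $C_i$ and $c_1$ below depend only on $H$. For $p\in\mathcal P$, the set $\operatorname{Fix}\varphi^p$ consists of at most $C_0X$ orbits.

**Step 1: few orbits force bars of large total length.** *For each $p\in\mathcal P$, the barcode of $H^{(p)}$ over $\mathbb F_p$ contains pairwise disjoint finite bars of total length at least $\delta p/3$, all with degrees within $C_1X+1$ of $p\Delta$.*

There are even vacant integers $m_-<p\Delta<m_+$, both within $C_1X$ of $p\Delta$. Consider a window $(-t,t)$ with $0<t<\delta p$. Divide it into thin windows, and let $W_0$ be the one containing $0$.

All the other thin windows contain only simple orbits. If $m$ is vacant, then by (F1) and Lemma 1(d) their groups $E_{m-1}$, $E_m$ and $E_{m+1}$ vanish. The exact sequences and Lemma 2 give
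$$\dim E_m(-t,t)=\dim E_m(W_0)=\sum_{j\ge m}\dim V'_j(W_0).$$

By (F1) and (F2), the summand $HF^{\rm loc}(x^p)$ of $V'(W_0)$ is nonzero and lies in degrees strictly between $m_-$ and $m_+$. Hence
$$\dim E_{m_-}(-t,t)>\dim E_{m_+}(-t,t).$$
By Lemma 1(c), $V_d(-t,t)\ne0$ for some $d\in[m_-,m_+]$. So either $t$ lies in a bar of degree $d$, or $-t$ lies in a bar of degree $d-1$.

This holds for almost every $t\in(0,\delta p)$. The bars with degrees in $[m_--1,m_+]$ therefore cover a set of measure at least $\delta p$. They are finite, because their degrees exceed $n$ for large $T$. The Vitali covering lemma gives the required disjoint subfamily.

**Step 2: these bars persist to other primes.** Fix $p\in\mathcal P$, and let $\ell_1,\ell_2,\dots$ be the lengths of the bars from Step 1. Choose $C_2$ with $C_2X\ge C_1X+1+n$ for all $X\ge2$.

For $k\in\mathcal P$, let $n_k(p)$ be the number of orbits in $\operatorname{Fix}\varphi^k$ whose mean index is within $C_2X$ of $p\Delta$. We claim that
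$$n_k(p)\ge\#\{i:\ell_i>2L|k-p|\}.\tag{4}$$

The flow of the longer of the two iterates is homotopic to the flow of the shorter one composed with the flow of $H^{(|k-p|)}$. So, by (F3), the barcodes of $H^{(p)}$ and $H^{(k)}$, **both taken over $\mathbb F_p$**, are matched with error at most $L|k-p|$.

The bars counted in (4) are all matched. They are disjoint, so their left ends are more than $2L|k-p|$ apart. The matched bars therefore have distinct left ends, and these are the actions of distinct orbits in $\operatorname{Fix}\varphi^k$. By (F1) and (F3), the mean indices of these orbits are within $C_2X$ of $p\Delta$. This proves (4).

**Step 3: most primes in $\mathcal P$ have many neighbours.** Call $p\in\mathcal P$ *sparse* if, for some $r\in(0,T]$,
$$|\mathcal P\cap(p-r,p+r)|<\frac{r\,|\mathcal P|}{5T}.$$

Choose one such interval for each sparse prime, and pass to a minimal subfamily covering the sparse primes. This subfamily has multiplicity at most $2$ and lies in $(-T/2,2T)$. Its radii therefore sum to at most $5T/2$. Hence at most $|\mathcal P|/2$ primes are sparse.

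Suppose $p$ is not sparse. Summing (4) over $k$ and using Step 1 gives
$$\sum_{k\in\mathcal P}n_k(p)\ \ge\ \frac{|\mathcal P|}{5T}\sum_i\min\Big(\frac{\ell_i}{2L},T\Big)\ \ge\ c_1|\mathcal P|,\qquad c_1=\frac15\min\Big(\frac{\delta}{12L},1\Big).\tag{5}$$

**Step 4: double counting.** Put $Y=X\max(1,3C_2/\Delta)$. Let $\mathcal S$ be a maximal set of non-sparse primes of $\mathcal P$ with mutual distances at least $Y$.

The intervals $[p\Delta-C_2X,\ p\Delta+C_2X]$ for $p\in\mathcal S$ are disjoint. Hence $\sum_{p\in\mathcal S}n_k(p)\le C_0X$ for each $k\in\mathcal P$. Together with (5), this gives
$$|\mathcal S|\le C_0X/c_1 .$$

By maximality, every non-sparse prime is at distance less than $Y$ from $\mathcal S$. By the Brun–Titchmarsh inequality [MV], an interval of length $y>1$ contains at most $2y/\log y$ primes. Therefore
$$\frac{|\mathcal P|}2\le\frac{C_0X}{c_1}\cdot\frac{4Y}{\log(2Y)},\qquad\text{and so}\qquad|\mathcal P|\le\frac{CX^2}{\log X}.$$
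This is the second assertion of Theorem C.

Finally, take $X=\varepsilon\sqrt T$ with $\varepsilon>0$ small and fixed. For large $T$ we get $|\mathcal P|\le3C\varepsilon^2T/\log T$. The interval $[T/2,T]$ contains $(1+o(1))\,T/(2\log T)$ primes. If $\varepsilon$ is small enough, at least $T/(4\log T)$ of them satisfy $s_p>\varepsilon\sqrt T$. Hence
$$P(T)\ge\frac{\varepsilon\,T^{3/2}}{4\log T}.\qquad∎$$
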